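\documentclass[letterpaper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,framed}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Diag}{\operatorname{Diag}}
\newcommand{\ri}{\operatorname{ri}}
\newcommand{\wt}{\widetilde}
\newcommand{\veps}{\varepsilon}
\newcommand{\Algo}{\textsf{FONS}}
\newcommand{\step}[1]{\smallskip\noindent$\boldsymbol{#1^o}$.}

\title{Online Portfolio Selection with Optimal Regret\\ in Quadratic Time per Round}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

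\begin{abstract}
In online portfolio selection, a trader rebalances her capital among $d$ assets for $T$ rounds and competes with the best fixed allocation. The fastest known algorithm with $O(d\log T)$ regret is VB-FTRL of J\'ez\'equel, Ostrovskii and Gaillard. It revisits the whole history and spends $\wt O(d^2(T+d))$ operations per round. We give a deterministic algorithm that spends $\wt O(d^2)$ operations in every round, and whose regret is within an absolute constant factor of the minimax value for all $d$ and $T$. It is an Online Newton Step with a logarithmic barrier that forgets the curvature of a past loss once the portfolio has moved far from where that loss was observed. Each forgotten loss lowers the regret by a constant, which makes the volumetric barrier unnecessary. Randomization reduces the memory from $\wt O(d^3)$ to $\wt O(d^2)$, even against an adaptive market. Against an oblivious market, it gives the optimal expected regret in total time $\wt O(dT+d^3)$, nearly linear in the size of the input when $T\ge d^2$.
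\end{abstract}

\section{Introduction}

Portfolio selection asks how capital should be divided among several assets. In the online version of the problem, due to Cover~\cite{cover}, the division is revised repeatedly and nothing is assumed about how prices move. There are $d\ge2$ assets and $T\ge1$ rounds. In round $t$ the trader commits to a portfolio $w_t$ in the standard simplex $\Delta_d$. The market then reveals a nonzero vector of returns $x_t\in\R^d_+$, and her capital is multiplied by $x_t^\top w_t$. She is judged by the \emph{regret}
\[
\Reg_T:=\sum_{t=1}^T\ell_t(w_t)-\min_{u\in\Delta_d}\sum_{t=1}^T\ell_t(u),
\qquad \ell_t(u):=-\log(x_t^\top u).
\]

The best possible guarantee is known. The minimax regret equals the worst-case redundancy of memoryless sources on $d$ letters~\cite{oc}, and hence (see~\cite{sw}) is of order
\begin{equation}\label{eq:Gamma}
\Gamma:=D+T\log(1+d/T),\qquad\text{where}\quad D:=d\log(1+T/d).
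\end{equation}
This is of order $d\log(eT/d)$ when $T\ge d$, and of order $T\log(ed/T)$ when $T\le d$. Cover's Universal Portfolios algorithm attains this rate, but it integrates over the simplex in every round.

J\'ez\'equel, Ostrovskii and Gaillard~\cite{jog} replaced integration by convex optimization. Their algorithm VB-FTRL has regret $O(d\log(T+d))$, takes $\wt O(d^2(T+d))$ time per round, and uses $O(dT+d^2)$ memory. Here $\wt O(\cdot)$ suppresses powers of $\log(T+d)$. The factor $T$ in the runtime comes from recomputing the leverage scores of all past observations. By analogy with least squares, those authors suggest that $O(d^2)$ per round is the best runtime compatible with optimal regret. This leaves the following question.

\begin{framed}
\centering\emph{Can the optimal regret be attained with $\wt O(d^2)$ operations per round?}
\end{framed}

To our knowledge, even $\wt O(d)$ regret with $\mathrm{poly}(d,\log T)$ time per round was open. We answer the question affirmatively. We also show that a randomized trader can be faster still if the market does not react to her.

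\begin{framed}
\begin{theorem}[cf.~Theorems~\ref{th:impl}, \ref{th:adaptive} and~\ref{th:oblivious}]\label{th:intro}
For all $d\ge2$ and $T\ge1$:
\begin{itemize}
\item[(a)] A deterministic algorithm has regret $O(\Gamma)$ on every market. It takes $\wt O(d^2)$ time in every round and uses $\wt O(d^3)$ memory.
\item[(b)] A randomized algorithm has regret $O(\Gamma+\log(1/\alpha))$ with probability at least $1-\alpha$ against every adaptive market. It takes $\wt O(d^2)$ time in every round and uses $\wt O(d^2)$ memory.
\item[(c)] A randomized algorithm has expected regret $O(\Gamma)$ on every fixed sequence of returns. It takes $\wt O(dT+d^3)$ time \textbf{in total} and uses $\wt O(d^2)$ memory.
\end{itemize}
\end{theorem}
\end{framed}

As in~\cite{jog}, time counts exact arithmetic operations and memory counts real numbers. Our absolute constants were chosen to keep the proofs short, and they are considerably larger than those of~\cite{jog}. We do not know whether the memory bound of~(b) can be reached deterministically with $O(\Gamma)$ regret.

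\paragraph{Contributions and outline of further sections.}
Section~\ref{sec:algo} introduces the algorithm, which we call \emph{Forgetful Online Newton Step} (\Algo). Section~\ref{sec:analysis} bounds its regret. The bound has a negative term proportional to the number of extra matrix updates, so computation is paid for by a surplus of capital. Section~\ref{sec:impl} uses this to prove~(a), and Section~\ref{sec:random} proves~(b) and~(c). Appendix~\ref{app} collects elementary facts.

\subsection{Overview of related work}

\begin{table}[t]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
\textbf{Algorithm}&\textbf{Regret}&\textbf{Runtime (per round)}&\textbf{Sources}\\\hline
Universal Portfolios&$d\log(T/d)$&$d^4T^{14}$&\cite{cover,kv}\\
Online Newton Step&$Gd\log T$&$d^2$ plus a projection&\cite{hak}\\
Soft-Bayes&$\sqrt{dT\log d}$&$d$&\cite{oll}\\
Ada-BARRONS&$d^2\log^4T$&$d^{2.5}T$&\cite{lwz}\\
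BISONS&$d^2\log^2T$&$\mathrm{poly}(d)$&\cite{zak}\\
AdaMix$+$DONS&$d^2\log^5T$&$d^3$&\cite{mr}\\
VB-FTRL&$d\log T$&$d^2T$&\cite{jog}\\\hline
\Algo&$d\log(T/d)$&$d^2$&Theorem~\ref{th:impl}\\
Sketched \Algo&$d\log(T/d)$&$d+d^3/T$ on average&Theorem~\ref{th:oblivious}\\\hline
\end{tabular}
\caption{Guarantees for $T\ge2d$, up to constants in the regret and logarithms in the runtime. The parameter $G$ is an assumed bound on the gradients. The last row concerns expected regret against an oblivious market.}
\label{tab}
\end{table}

Table~\ref{tab} lists the main earlier results. A recent account~\cite{lt} still names VB-FTRL as the best available method.

Online Newton Step (ONS)~\cite{hak} replaces each loss by a quadratic surrogate. A surrogate stays below its loss on the whole simplex only if its curvature is scaled down by a factor of order $G$. Ada-BARRONS~\cite{lwz} and BISONS~\cite{zak} avoid $G$ by adding a logarithmic barrier and restarting at moments when the regret is provably nonpositive. They scale the curvature down by a factor $\wt O(d)$, which leads to $\wt O(d^2)$ regret. At the other extreme one can keep the exact losses, add a logarithmic barrier and follow the leader. This was conjectured to be optimal in~\cite{open}, and the conjecture was refuted in~\cite{zak}. VB-FTRL repairs that method with a volumetric barrier.

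BISONS is the closest predecessor of our algorithm. We take from it, and from~\cite{lwz}, the idea of paying for restarts with negative regret. It also has a linear bias term, which resembles the linearized barrier below. Moreover, its analysis extends each quadratic surrogate by a tangent line, although the algorithm itself discards everything as soon as one surrogate might become invalid. We instead carry out the replacement by a tangent inside the algorithm, for one loss at a time. This lets us keep a constant fraction of the curvature.

\paragraph{Connections with barrier methods and sketching.}
Dropping old constraints is a familiar device in cutting-plane methods. In particular, Atkinson and Vaidya~\cite{av} re-examine a constraint when its slack has doubled. Updating a barrier Hessian lazily, coordinate by coordinate, goes back to Karmarkar~\cite{kar}. For losses with bounded gradients, ONS has been accelerated by approximate Newton steps in~\cite{mg} and by other means in~\cite{wzz}. Our rule for storing observations is a deterministic relative of online row sampling~\cite{cmp}. The signed sums of Section~\ref{sec:random} are those of CountSketch~\cite{ccf}, which Clarkson and Woodruff~\cite{cw} combined with subsampling to sketch Huber-type objectives.

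\section{Proposed algorithm and its connection with Online Newton Step}\label{sec:algo}

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$. The $i$th entry of $x$ is $x[i]$, the canonical basis vectors are $e_i$, and $\ones$ is the all-ones vector. The entrywise product is $x\circ y$; quotients and powers of vectors are entrywise too. For a positive semidefinite $S$ we let $\|x\|_S^2=x^\top Sx$. On the relative interior $\ri(\Delta_d)$ we use the logarithmic barrier and its linearization at a positive vector $a$:
\[
R(u):=-\sum_{i\in[d]}\log(d\,u[i]),\qquad
R_a(u):=\sum_{i\in[d]}\Big(1-\frac{u[i]}{a[i]}-\log(d\,a[i])\Big)\le R(u).
\]
To a positive definite $H$ we associate its inverse on the hyperplane $\ones^\perp$,
\[
\Sigma:=H^{-1}-\frac{H^{-1}\ones\ones^\top H^{-1}}{\ones^\top H^{-1}\ones}.
\]
It satisfies
\begin{equation}\label{eq:Sigma}
0\preceq\Sigma\preceq H^{-1},\qquad\Sigma\ones=0,\qquad\Sigma H\Sigma=\Sigma,\qquad H\Sigma g\in g+\R\ones .
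\end{equation}
Also $\|g\|_\Sigma^2=\max_{v\perp\ones}(2g^\top v-\|v\|_H^2)$, so $\Sigma$ decreases when $H$ increases.

\paragraph{Reduction to a grid.}
Let $\cU$ consist of all $u\in\Delta_d$ such that $(T+d)u$ has positive integer entries. By Lemma~\ref{lem:grid}, $R\le D$ on $\cU$, $\log|\cU|\le\Gamma$, and any sequence of played portfolios satisfies
\begin{equation}\label{eq:grid}
\Reg_T\le\max_{u\in\cU}\sum_{t\in[T]}[\ell_t(w_t)-\ell_t(u)]+T\log(1+d/T).
\end{equation}

\subsection{Algorithm and main result}

All our algorithms share one update, with parameters $\lambda\ge10^4$ and $\delta:=1/50$. Before step $n$, its state consists of a portfolio $w_n$, two lagging copies $a_n$ and $c_n$ of that portfolio, a residual $r_n\in\R^d$, and a set $\cA_n\subseteq[n-1]$ of \emph{active} indices. Initially $w_1=a_1=c_1=\ones/d$, $r_1=0$ and $\cA_1=\emptyset$.

\begin{framed}
\noindent\textbf{Core update, step $n$.} The input is a pair $g_n,h_n\in\R^d$.
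\begin{enumerate}
\item Let $H_n:=\lambda\Diag(c_n)^{-2}+\frac12\sum_{j\in\cA_n\cup\{n\}}h_jh_j^\top$, and let $\Sigma_n$ be associated to $H_n$.
\item Set $v_n:=\Sigma_n(g_n+r_n)$ and $w_{n+1}:=w_n+v_n$.
\item Let $a_{n+1}[i]$ be the point of $\big[e^{-\delta}w_{n+1}[i],\,e^{\delta}w_{n+1}[i]\big]$ nearest to $a_n[i]$, and set
\[
r_{n+1}:=\lambda\Big(\frac{v_n}{c_n^2}+\frac1{w_{n+1}}-\frac1{w_n}\Big)+\frac\lambda{10}\Big(\frac1{a_{n+1}}-\frac1{a_n}\Big).
\]
\item If $|\log(a_{n+1}[i]/c_n[i])|\ge\delta$, \emph{refresh} coordinate $i$ by setting $c_{n+1}[i]:=a_{n+1}[i]$. Otherwise keep $c_{n+1}[i]:=c_n[i]$.
\item Obtain $\cA_{n+1}$ by \emph{deleting} some indices from $\cA_n\cup\{n\}$.
\end{enumerate}
\end{framed}

We call refreshes and deletions \emph{corrections}. Given the inverse of the current matrix $H$, items 1--3 cost $O(d^2)$. Each correction is a rank-one change of $H$ that keeps it positive definite, so it costs another $O(d^2)$ by the Sherman--Morrison formula.

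The algorithm \Algo{} takes $\lambda=10^4$, plays $w_t$ in round $t$, and performs step $t$ with the rule
\begin{equation}\label{eq:FONS}
g_t=h_t=\frac{x_t}{x_t^\top w_t};\qquad\text{delete every $j\in\cA_t\cup\{t\}$ with }\ g_j^\top c_{t+1}\ge\frac32 .
\tag{\Algo}
\end{equation}
It does not need to know $T$.

\begin{framed}
\begin{theorem}[Regret of \Algo]\label{th:main}
For every $T$ and every sequence of returns, the portfolios of \Algo{} lie in $\ri(\Delta_d)$ and satisfy
\[
\Reg_T\le 11004\,d\log(1+T/d)+T\log(1+d/T).
\]
The algorithm makes at most $5T$ corrections.
\end{theorem}
\end{framed}

\paragraph{The model behind the update.}
Put $\zeta_j(u):=h_j^\top(u-w_j)$. If $j$ is deleted at step $n$, put $\theta_j:=\frac12\zeta_j(w_{n+1})$. We shall see that the core update tracks the minimizer over $\Delta_d$ of the convex function
\begin{equation}\label{eq:model}
F_n(u):=-\sum_{j<n}g_j^\top(u-w_j)+\sum_{j\in\cA_n}\frac{\zeta_j(u)^2}4+\sum_{j<n,\;j\notin\cA_n}\big(\theta_j\zeta_j(u)-\theta_j^2\big)+\lambda R(u)+\frac\lambda{10}R_{a_n}(u),
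\end{equation}
using one quasi-Newton step per input. In \Algo, an active index contributes the ONS surrogate $-\zeta_j+\zeta_j^2/4$ of the function $\ell_j-\ell_j(w_j)=-\log(1+\zeta_j)$. Deleting the index replaces this parabola by its tangent at the current portfolio.

\section{Regret analysis for \Algo}\label{sec:analysis}

\subsection{Overview of the proof and the role of forgetting}

As usual for second-order methods, round $t$ adds about $\|g_t\|^2_{\Sigma_t}$ to the regret. The barrier makes each such term $O(1/\lambda)$. The difficulty is to bound their sum, since $H_t$ is not monotone in $t$.

We split the rounds in two. The indices that are never deleted stay in $H_t$ from their insertion onwards, so the log-determinant argument of ONS applies to them. An index is deleted when $\zeta_j$ is about $1/2$. At that point the tangent to the surrogate lies below the true loss everywhere, with a gap of at least an absolute constant. The switch to the tangent changes neither the value nor the gradient of the model at the current portfolio. So the gap is a pure gain, and it exceeds the $O(1/\lambda)$ cost of the round.

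The term $R_{a_n}$ plays the same part for the diagonal of $H_n$. Whenever $a_n$ is dragged towards the portfolio, the value of the model rises in proportion to the distance covered. This pays for the refreshes.

\subsection{Properties of the core update}

Consider $N$ steps of the core update, with arbitrary vectors $h_n$ and arbitrary deletions. Throughout this subsection the inputs are assumed \emph{admissible}, meaning that $\|g_n\|_{\Sigma_n}\le1/4$. For $j\in\cA_{N+1}$ put $\theta_j:=\frac12\zeta_j(w_{N+1})$, and define
\[
V:=\sum_{n\in[N]}\sum_{i\in[d]}\Big|\log\frac{a_{n+1}[i]}{a_n[i]}\Big| .
\]
There are at most $V/\delta=50V$ refreshes.

\begin{lemma}[Stability]\label{lem:stable}
All iterates lie in $\ri(\Delta_d)$ and satisfy $|\log(w_n[i]/c_n[i])|\le2\delta$. For $n\in[N]$,
\begin{equation}\label{eq:stable}
\|v_n\|_{H_n}\le\frac13,\qquad |v_n[i]|\le\frac{c_n[i]}{300},\qquad
\frac{e^{2\delta}}{\sqrt\lambda}\,\|w_{n+1}\circ r_{n+1}\|_2\le\frac15\|v_n\|_{H_n}.
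\end{equation}
One step changes $\log w[i]$ by at most $\delta$ and $\log c[i]$ by at most $2\delta$.
\end{lemma}

\begin{proof}
We use induction on $n$, with the convention $\|v_0\|_{H_0}=0$. While the iterates are positive, items 3 and 4 ensure $|\log(w_n[i]/a_n[i])|\le\delta$ and $|\log(a_n[i]/c_n[i])|\le\delta$. Since $\Sigma_n\preceq\lambda^{-1}\Diag(c_n)^2$, the induction hypothesis and~\eqref{eq:Sigma} give
\begin{equation}\label{eq:recursion}
\|v_n\|_{H_n}=\|g_n+r_n\|_{\Sigma_n}\le\|g_n\|_{\Sigma_n}+\tfrac15\|v_{n-1}\|_{H_{n-1}}\le\tfrac14+\tfrac1{15}<\tfrac13 .
\end{equation}
The second bound in~\eqref{eq:stable} follows from $\sqrt\lambda\,\|v_n/c_n\|_2\le\|v_n\|_{H_n}$. Together with $\ones^\top v_n=0$, it shows that $w_{n+1}\in\ri(\Delta_d)$ and that $\log w[i]$ moves by at most $\delta$. Then $\log a[i]$ moves by at most $\delta$, and $\log c[i]$ by at most $2\delta$.

For the third bound, fix a coordinate, drop the indices, and mark the new values with primes. Then
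\[
w'r'=\lambda\,\frac vc\Big(\frac{w'}c-\frac cw\Big)+\frac\lambda{10}\Big(\frac{w'}{a'}-\frac{w'}a\Big).
\]
The first bracket is at most $2\sinh(2\delta)+1/300$ in absolute value. The number $w'/a'$ is the projection of $w'/a$ onto $[e^{-\delta},e^\delta]$, and $w/a$ belongs to this interval. So the second bracket is at most $|v|/a\le e^\delta|v|/c$ in absolute value. Altogether $|w'r'|\le0.186\,\lambda|v|/c$. Since $0.186\,e^{2\delta}<1/5$, summing the squares over the coordinates completes the induction.
\end{proof}

\begin{proposition}[Key inequality]\label{prop:key}
For every $u\in\ri(\Delta_d)$,
\begin{equation}\label{eq:key}
\sum_{n\in[N]}g_n^\top(u-w_n)\le\sum_{n\in[N]}\big(\theta_n\zeta_n(u)-\theta_n^2\big)+1.1\lambda R(u)+2\sum_{n\in[N]}\|g_n\|^2_{\Sigma_n}-\frac\lambda{520}V .
\end{equation}
\end{proposition}

\begin{proof}
Write $\equiv$ for equality of vectors modulo $\R\ones$.

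\step1 We show that $\nabla F_n(w_n)\equiv-r_n$. This is clear for $n=1$. Assume it for $n$, and let
\[
\wt F(u):=F_n(u)-g_n^\top(u-w_n)+\tfrac14\zeta_n(u)^2 .
\]
Then $\wt F(w_n)=F_n(w_n)$ and $\nabla\wt F(w_n)\equiv-r_n-g_n\equiv-H_nv_n$. The function $\wt F-\lambda R$ is quadratic with Hessian $H_n-\lambda\Diag(c_n)^{-2}$. Therefore
\[
\nabla\wt F(w_{n+1})\equiv-\lambda\Big(\frac{v_n}{c_n^2}+\frac1{w_{n+1}}-\frac1{w_n}\Big).
\]
We pass from $\wt F$ to $F_{n+1}$ in two moves. First, some parabolas are replaced by their tangents at $w_{n+1}$, which preserves the value and the gradient at that point. Second, $R_{a_n}$ is replaced by $R_{a_{n+1}}$, which adds $-\frac\lambda{10}(1/a_{n+1}-1/a_n)$ to the gradient. Hence $\nabla F_{n+1}(w_{n+1})\equiv-r_{n+1}$.

\step2 Next we follow the value of the model. By convexity and $\ones^\top v_n=0$,
\[
\wt F(w_{n+1})\ge F_n(w_n)-\|v_n\|^2_{H_n}.
\]
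The derivative of $R_a(w_{n+1})$ with respect to $\log a[i]$ is $w_{n+1}[i]/a[i]-1$. If $a[i]$ moves up in item~3, this derivative is at least $e^\delta-1$ along the way. If $a[i]$ moves down, it is at most $e^{-\delta}-1$. In both cases $R_a(w_{n+1})$ grows by at least $(1-e^{-\delta})\,|\log(a_{n+1}[i]/a_n[i])|$. Since $F_1(w_1)=0$ and $1-e^{-\delta}\ge1/52$, we obtain
\begin{equation}\label{eq:value}
F_{N+1}(w_{N+1})\ge\frac\lambda{520}V-\sum_{n\in[N]}\|v_n\|^2_{H_n}.
\end{equation}

\step3 Let $w=w_{N+1}$ and $r=r_{N+1}$. Replace all remaining parabolas in $F_{N+1}$ by their tangents at $w$, and call the result $F$. Then $F-\lambda R$ is affine, $F(w)=F_{N+1}(w)$ and $\nabla F(w)\equiv-r$. Put $z_i=u[i]/w[i]-1$ and $\vartheta_i=w[i]r[i]/\lambda$. By~\eqref{eq:stable} we have $|\vartheta_i|\le1/2$, so Lemma~\ref{lem:scalar}(i) and~\eqref{eq:stable} give
\begin{equation}\label{eq:nearmin}
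F(u)-F(w)=\lambda\sum_{i\in[d]}\big[(1-\vartheta_i)z_i-\log(1+z_i)\big]\ge-\lambda\sum_{i\in[d]}\vartheta_i^2\ge-\frac1{25}\|v_N\|^2_{H_N}.
\end{equation}
By~\eqref{eq:recursion} and Minkowski's inequality, $\sum_n\|v_n\|^2_{H_n}\le\frac{25}{16}\sum_n\|g_n\|^2_{\Sigma_n}$. With~\eqref{eq:value} and~\eqref{eq:nearmin} this yields $F(u)\ge\frac\lambda{520}V-2\sum_n\|g_n\|^2_{\Sigma_n}$. Writing out $F(u)$ and using $R_a\le R$ gives~\eqref{eq:key}.
\end{proof}

\begin{lemma}[Indices that are never deleted]\label{lem:survive}
One has
\[
\frac12\sum_{n\in\cA_{N+1}}\|h_n\|^2_{H_n^{-1}}\le2V+d\log\Big(1+\frac1{2\lambda d}\sum_{n\in[N]}\|c_n\circ h_n\|_2^2\Big).
\]
\end{lemma}

\begin{proof}
Let $\bar c$ and $\underline c$ be the entrywise maximum and minimum of $c_1,\dots,c_N$. Every value of $c[i]$ is also a value of $a[i]$, so $\sum_i\log(\bar c[i]/\underline c[i])\le V$. Define
\[
\bar H_n:=\lambda\Diag(\bar c)^{-2}+\frac12\sum_{j\in\cA_{N+1},\;j\le n}h_jh_j^\top .
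\]
Then $\bar H_n\preceq H_n$. For $n\in\cA_{N+1}$ it follows that
\[
\tfrac12\|h_n\|^2_{H_n^{-1}}\le\tfrac12\|h_n\|^2_{\bar H_n^{-1}}=1-\frac{\det\bar H_{n-1}}{\det\bar H_n}\le\log\frac{\det\bar H_n}{\det\bar H_{n-1}} .
\]
These terms sum to $\log(\det\bar H_N/\det\bar H_0)$. Replacing $\bar c$ by $\underline c$ in $\bar H_N$ bounds this quantity by
\[
2V+\log\det\Big(I+\frac1{2\lambda}\sum_{n\in\cA_{N+1}}(\underline c\circ h_n)(\underline c\circ h_n)^\top\Big).
\]
It remains to apply the inequality of arithmetic and geometric means to the eigenvalues.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

For use in Section~\ref{sec:impl} we prove slightly more. Run \Algo{} for $N\le T$ steps, and allow any of the deletions of step $N$ to be omitted. Let $m$ be the number of corrections and $B:=11004D$. We claim that $m\le5N$ and that
\begin{equation}\label{eq:surplus}
\sum_{t\in[N]}[\ell_t(w_t)-\ell_t(u)]\le B-0.003\,m-0.1\sum_{t\in[N]}\theta_t^2\qquad\text{for all }u\in\cU .
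\end{equation}
The theorem then follows from~\eqref{eq:grid}.

\step1 Since $g_t\ge0$ and $g_t^\top w_t=1$, we have $\|c_t\circ g_t\|_2\le c_t^\top g_t\le e^{2\delta}$. Hence
\begin{equation}\label{eq:leverage}
\|c_t\circ g_t\|_2^2\le1.1,\qquad\|g_t\|^2_{\Sigma_t}\le1.1/\lambda .
\end{equation}
By induction, all inputs are admissible and Lemma~\ref{lem:stable} applies.

Every $j\in\cA_t\cup\{t\}$ satisfies $g_j^\top c_t<3/2$, and so
\[
0\le g_j^\top w_{t+1}\le\tfrac32\big(e^{2\delta}+\tfrac1{300}\big)<2 .
\]
As $\zeta_j(u)=g_j^\top u-1$, this shows that $|\theta_j|\le1/2$ for all $j$. On the other hand,
\begin{equation}\label{eq:stale}
g_j^\top c_{t+1}\ge\tfrac32\quad\Longrightarrow\quad\zeta_j(w_{t+1})\ge\tfrac32e^{-2\delta}-1>0.4 .
\end{equation}
Thus every deleted index has $\theta_j\ge1/5$.

\step2 Let $K$ be the number of deletions. Apply Lemma~\ref{lem:survive} to the indices that are never deleted, and~\eqref{eq:leverage} to the others. This gives
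\[
2\sum_{t\in[N]}\|g_t\|^2_{\Sigma_t}\le8V+4D+0.001K .
\]
By Lemma~\ref{lem:scalar}(i),
\[
\ell_t(w_t)-\ell_t(u)=\log(1+\zeta_t(u))\le(1-\theta_t)\zeta_t(u)+\tfrac45\theta_t^2 .
\]
Summing over $t$ and using~\eqref{eq:key}, with $R(u)\le D$ and $\lambda/520>19$, we find
\[
\sum_{t\in[N]}[\ell_t(w_t)-\ell_t(u)]\le B-11V+0.001K-0.2\sum_{t\in[N]}\theta_t^2 .
\]
Now $0.1\sum_t\theta_t^2\ge0.004K$ and $m\le50V+K$. This proves~\eqref{eq:surplus}.

\step3 Finally, apply~\eqref{eq:key} at $u=\ones/d$, where $R(u)=0$. Since $(1-\theta_t)\zeta_t(u)\ge-3/2$, we get $19V\le1.501N$ by~\eqref{eq:leverage}. Therefore $m\le50V+K\le5N$.\qed

\section{Efficient implementation}\label{sec:impl}

By Theorem~\ref{th:main}, the matrix updates of \Algo{} cost $O(d^2)$ per round on average. Two obstacles remain. The deletion rule inspects all past observations, and many corrections may fall in the same round. The negative terms in~\eqref{eq:surplus} let us remove both. From now on the horizon $T$ is known.

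\paragraph{The procedure.}
Put $M:=1000B$. The rounds are divided into \emph{epochs}, each of which starts a new run of \Algo. Within an epoch the steps are numbered $n=1,2,\dots$, and we make three changes.
\begin{enumerate}
\item \emph{Selective storage.} Starting from $J_1:=I$, compute
\[
f_n:=g_n-\ones,\qquad\omega_n:=\frac1{\max\{1,\;M\|f_n\|^2_{J_n^{-1}}\}},\qquad J_{n+1}:=J_n+\omega_nf_nf_n^\top .
\]
Every $g_n$ enters the matrix $H$, but $g_n$ is stored only if $\omega_n<1$. Only stored indices can be deleted. For each of them we maintain the number $g_j^\top c$.
\item \emph{Restarts.} Let $m$ count the corrections in the epoch so far. The epoch is \emph{completed} after step $n$ if $m\ge M/2$ or $\|w_{n+1}\|^2_{J_{n+1}}\ge M/10$.
\item \emph{Idle rounds.} At most $L:=\lceil1000\log d\rceil$ corrections are executed per round. If a step needs more, the trader plays $\ones/d$ and ignores the returns until the step is finished.
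\end{enumerate}

\subsection{Regret and computational guarantees}

\begin{theorem}\label{th:impl}
This deterministic procedure satisfies the regret bound of Theorem~\ref{th:main}. Its total runtime is $O(Td(d+\log T))$, each round takes $O(d^2\log^3(T+d))$ time, and the memory is $O(d^2+d\min\{T,\,d^2\log^2(T+d)\})$.
\end{theorem}

\begin{proof}
Consider an epoch with $N$ steps. If the game ends during a step, we finish that step for the purposes of the analysis.

\step1 We first check that no deletion is missed before the last step. For $u\in\Delta_d$ we have $\zeta_j(u)=f_j^\top u$. By the Cauchy--Schwarz inequality, for all $j\le n$,
\begin{equation}\label{eq:monitor}
\omega_j\,\zeta_j(u)^2\le\omega_j\|f_j\|^2_{J_j^{-1}}\|u\|^2_{J_j}\le\frac1M\|u\|^2_{J_{n+1}} .
\end{equation}
If $n<N$ and $j$ is not stored, this gives $\zeta_j(w_{n+1})^2<0.1<0.4^2$. By~\eqref{eq:stale}, \Algo{} would not delete $j$ at step $n$ either. Hence~\eqref{eq:surplus} and the bound $m\le5N$ hold for the epoch.

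\step2 Fix $u\in\cU$. An idle round adds at most $\log d$ to the regret against $u$, and there are at most $m/L$ such rounds. So the regret of the epoch against $u$ is at most
\begin{equation}\label{eq:epoch}
B-0.002\,m-0.1\sum_{j\in[N]}\theta_j^2 .
\end{equation}
We claim that this is nonpositive if the epoch is completed. This is immediate when $m\ge M/2$. Otherwise $X:=\|w_{N+1}\|^2_{J_{N+1}}\ge M/10$. Fewer than $M/2$ indices were deleted before step $N$, and we apply~\eqref{eq:monitor} to them. Every other index has $\zeta_j(w_{N+1})=2\theta_j$. Thus
\[
X=\|w_{N+1}\|_2^2+\sum_{j\in[N]}\omega_j\,\zeta_j(w_{N+1})^2\le1+\frac X2+4\sum_{j\in[N]}\theta_j^2 ,
\]
and $0.1\sum_j\theta_j^2\ge M/800-1/40\ge B$. The claim follows. Summing~\eqref{eq:epoch} over the epochs and using~\eqref{eq:grid} proves the regret bound.

\step3 Next we count the stored vectors. Each of them multiplies $\det J$ by $1+1/M$. Since $|f_n[i]|\le1/w_n[i]$, Hadamard's inequality gives
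\[
\log\det J_{N+1}\le\sum_{i\in[d]}\log\Big(1+T\max_{n\le N}w_n[i]^{-2}\Big).
\]
Suppose that coordinate $i$ was refreshed $m_i$ times before step $N$. By Lemma~\ref{lem:stable}, $\log(1/w_n[i])\le\log d+2\delta(1+m_i)$ for $n\le N$. As $\sum_im_i<M/2$ and $M=O(d\log(T+d))$, we get $\log\det J_{N+1}=O(d\log(T+d))$. So the number $s$ of stored vectors is $O(d^2\log^2(T+d))$. Also $s\le N$, and the memory bound follows.

\step4 Apart from its corrections, a step costs $O(d^2)$, including the updates of $J$ and $J^{-1}$. A deletion costs $O(d^2)$. A refresh changes one entry of $c$, so it costs $O(d^2+s)$, including the update and inspection of all the numbers $g_j^\top c$. A step without refreshes causes no deletions. Hence a round costs $O(L(d^2+s))$.

An epoch has at most $5N$ corrections, of which at most $M/2+d$ are refreshes. Its total cost is therefore $O(Nd^2+(M+d)N)=O(Nd(d+\log T))$.
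\end{proof}

\begin{remark}[Trading regret for time]
Hold each portfolio $w$ for $b$ rounds, padding the last batch with returns $\ones$, and report only the average $\bar x$ of the vectors $x_t/x_t^\top w$. Then $\bar x^\top w=1$, and by concavity the regret of the batch against $u$ is at most $b\log(\bar x^\top u)$. This standard batching multiplies the regret bound by at most $b$. For $b=d\le T$ it gives a deterministic algorithm with regret $O(d^2\log T)$ and average time $O(d+\log T)$ per round.
\end{remark}

\section{Randomized implementations}\label{sec:random}

We now call the core update only once per \emph{block} of rounds. The curvature of a whole block is represented by one random signed sum of its gradients, so an epoch stores only $O(D)$ vectors. Within a block the trader follows the accumulated gradient. What she earns by this pays for the delay in the update.

\subsection{Algorithms and guarantees}

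Set
\[
\lambda:=10^7,\qquad\veps:=10^{-4},\qquad B':=2\lambda D,\qquad M':=6B'/\veps .
\]
Each epoch starts a new run of the core update and has a parameter $\tau\ge1$. Let $H_n^-$ be the matrix $H_n$ without the term $\frac12h_nh_n^\top$, and let $\Sigma_n^-\succeq\Sigma_n$ be associated to it. Both are known before step $n$. Block $n$ uses a positive semidefinite matrix $S_n$ with $S_n\ones=0$, specified below.

\begin{framed}
\noindent\textbf{Block $n$.} Start from $G=Y=0\in\R^d$ and $Q=0$. In each round $t$ of the block:
\begin{enumerate}
\item Play $\wt w_t:=w_n+10\,S_nG$, observe $x_t$, and let $y_t:=x_t/x_t^\top w_n$.
\item Draw $\xi_t\in\{-1,0,1\}$ independently, with $\Pr(\xi_t=1)=\Pr(\xi_t=-1)=\frac1{2\tau}$.
\item Add $y_t/\tau$ to $G$, add $\xi_ty_t$ to $Y$, and add $\|y_t\|_{S_n}^2/\tau$ to $Q$.
\item If $\|G\|_{S_n}\ge1/10$, close the block as a \emph{trend} block. Otherwise, if $Q\ge\veps$, close it as a \emph{noise} block.
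\end{enumerate}
Let $I_n$ be the set of rounds of the block. A noise block is \emph{accepted} if
\[
\|Y\|^2_{\Sigma_n^-}\ge\veps/4\qquad\text{and}\qquad\|c_n\circ Y\|_2^2\le\lambda|I_n| .
\]
Perform step $n$ with $g_n:=G$. Take $h_n:=Y/2$ if the block is accepted, and $h_n:=0$ otherwise. Delete every $j\in\cA_n\cup\{n\}$ with $|\zeta_j(w_{n+1})|\ge1$.
\end{framed}

In this section $m$ counts the closed blocks and the corrections of the epoch together. The epoch is completed after the first step at which $m\ge M'$. Idle rounds are inserted between blocks as before, now with $L:=\lceil2\veps^{-1}\log d\rceil$. There are two variants.

\paragraph{Exact variant.} Take $S_n:=\Sigma_n^-$, and $\tau=1$ in every epoch.

\paragraph{Sketched variant.} Take $\tau=1,2,4,\dots$ in successive epochs. Write $H_n^-=UU^\top$, where $U$ consists of the columns of $\sqrt\lambda\Diag(c_n)^{-1}$ and the nonzero vectors $h_j/\sqrt2$, $j\in\cA_n$. For each block draw a new matrix $\Pi$ with $k:=\lceil200\log(T+d)\rceil$ rows and independent uniform entries $\pm k^{-1/2}$. Store the $k\times d$ matrix $E_n:=\Pi U^\top\Sigma_n^-$, and use $S_n:=E_n^\top E_n$ in this factored form. At the start and at the end of the block, respectively, check that
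\begin{equation}\label{eq:checks}
\|e_i\|^2_{S_n}\le\frac{2c_n[i]^2}\lambda\quad\text{for all }i\in[d],\qquad\qquad\|g_n\|_{\Sigma_n^-}\le\frac14 .
\end{equation}
If a check fails, play $\ones/d$ for the rest of the game.

\medskip
A market is \emph{adaptive} if $x_t$ may depend on the portfolios played in rounds $1,\dots,t$. It does not otherwise observe the trader's random bits.

\begin{theorem}\label{th:adaptive}
Against any adaptive market and for any $\alpha\in(0,1)$, the exact variant satisfies
\[
\Reg_T\le B'+2\Gamma+\log(2/\alpha)
\]
with probability at least $1-\alpha$. Its memory and its time in each round are $O(d^2\log(T+d))$.
\end{theorem}

\begin{theorem}\label{th:oblivious}
For any fixed sequence of returns, the sketched variant satisfies $\E\,\Reg_T\le B'+\Gamma+1$. On every run its memory is $O(d^2\log(T+d))$ and its total time is
\[
O\big(dT\log(T+d)+d^3\log^4(T+d)\big).
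\]
\end{theorem}

\subsection{Analysis common to both variants}

Call $S_n$ \emph{accurate} if
\[
\tfrac12\|y\|^2_{\Sigma_n^-}\le\|y\|^2_{S_n}\le2\|y\|^2_{\Sigma_n^-}
\]
for the following vectors $y$: the basis vectors $e_i$, the vectors $x_t/x_t^\top w_n$ for all $t$ from the start of the block up to $T$, and the prefix sums of the latter. There are at most $d+2T$ of them. In the exact variant $S_n$ is always accurate.

Let $\phi:=\log\cosh$. For $u\in\cU$ and $t\in I_n$ put $z_t:=y_t^\top(u-w_n)$, and define
\[
Z_n:=\sum_{t\in I_n}\xi_tz_t,\qquad X_n(u):=\phi(Z_n)-\frac1\tau\sum_{t\in I_n}\phi(z_t),
\]
\[
W_n:=\tfrac1{20}\,\mathbb I\{\text{block $n$ is a noise block}\}-\mathbb I\{\text{block $n$ is accepted}\}.
\]
The next proposition bounds the regret in terms of these two errors. The lemma after it shows that they have no upward drift.

\begin{proposition}\label{prop:path}
Consider the rounds that precede the first block with an inaccurate matrix, or all rounds if there is no such block. In these rounds the played portfolios lie in $\ri(\Delta_d)$ and~\eqref{eq:checks} holds. The regret against any $u\in\cU$ over these rounds is at most
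\begin{equation}\label{eq:path}
B'+\sum_n\tau_n\big(\tfrac12X_n(u)+0.016\,W_n\big).
\end{equation}
Here the sum runs over the corresponding blocks of all epochs, and $\tau_n$ is the parameter of block $n$.
\end{proposition}

\begin{proof}
Fix an epoch. If the game ends inside a block, we treat that block as one more step, with $h_n=0$ and no deletions.

\step1 Accuracy implies the first condition in~\eqref{eq:checks}. That condition in turn gives
\begin{equation}\label{eq:small}
\|y_t\|_{S_n}^2\le\Big(\sum_{i\in[d]}y_t[i]\,\|e_i\|_{S_n}\Big)^2\le\frac2\lambda(c_n^\top y_t)^2\le\frac{2.2}\lambda<10^{-6}.
\end{equation}
When $\wt w_t$ is played we have $\|G\|_{S_n}<1/10$. Therefore
\begin{equation}\label{eq:feasible}
|\wt w_t[i]-w_n[i]|\le\|e_i\|_{S_n}\le w_n[i]/2 ,
\end{equation}
and $\wt w_t\in\ri(\Delta_d)$. Moreover, $\|g_n\|_{\Sigma_n}\le\|g_n\|_{\Sigma_n^-}\le\sqrt2\cdot0.101<1/4$, so the inputs are admissible.

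\step2 We bound the earnings within a block. Let $\rho_t:=y_t^\top(\wt w_t-w_n)$, so that $|\rho_t|\le\|y_t\|_{S_n}$. Let $Q_n$ be the final value of $Q$; by~\eqref{eq:small}, $6Q_n\le7\veps$. Expanding $\|g_n\|^2_{S_n}$ shows that $\frac1\tau\sum_{t\in I_n}\rho_t=5(\|g_n\|^2_{S_n}-Q_n/\tau)$. Since $\log(1+\rho)\ge\rho-\rho^2$ for $|\rho|\le1/2$, we get
\[
\frac1\tau\sum_{t\in I_n}\log(1+\rho_t)\ge5\|g_n\|^2_{S_n}-6Q_n\ge5\|g_n\|^2_{S_n}-7\veps .
\]
Now $\ell_t(\wt w_t)-\ell_t(u)=\log(1+z_t)-\log(1+\rho_t)$. By Lemma~\ref{lem:scalar}(ii),
\begin{equation}\label{eq:block}
\frac1\tau\sum_{t\in I_n}[\ell_t(\wt w_t)-\ell_t(u)]\le g_n^\top(u-w_n)-\frac1{2\tau}\sum_{t\in I_n}\phi(z_t)-5\|g_n\|^2_{S_n}+7\veps .
\end{equation}

\step3 For $j\in\cA_n\cup\{n\}$ we have $|\zeta_j(w_n)|<1$ and $|h_j^\top v_n|\le\sqrt2\,\|v_n\|_{H_n}<1$. So $|\theta_j|\le1$ for all $j$, and each of the $K$ deleted indices has $|\theta_j|\ge1/2$. For an accepted block $\zeta_n(u)=Z_n/2$, and Lemma~\ref{lem:scalar}(iii) gives
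\[
\theta_n\zeta_n(u)-\theta_n^2\le\tfrac12\phi(Z_n)-\tfrac12\theta_n^2 .
\]
For the other blocks this holds because $\theta_n=0$. Sum~\eqref{eq:block} over the epoch and apply~\eqref{eq:key}, using $2\|g_n\|^2_{\Sigma_n}\le4\|g_n\|^2_{S_n}$. The regret over the non-idle rounds, divided by $\tau$, is then at most
\begin{equation}\label{eq:mid}
1.1\lambda D-\frac\lambda{520}V-\frac K8+\sum_n\big(7\veps-\|g_n\|^2_{S_n}\big)+\frac12\sum_nX_n(u).
\end{equation}

\step4 Suppose that there are $N_0$ noise blocks, $P$ of them accepted, and $N_1$ trend blocks. A trend block has $7\veps-\|g_n\|_{S_n}^2\le-\veps$. Allowing for one unfinished block, the first sum in~\eqref{eq:mid} is at most $8\veps N_0-\veps(N_0+N_1)+7\veps$.

An accepted block has $p:=\frac12\|h_n\|^2_{(H_n^-)^{-1}}\ge\veps/32$, and so $\frac12\|h_n\|^2_{H_n^{-1}}=p/(1+p)\ge\veps/33$. Lemma~\ref{lem:survive} and the second acceptance test now give $P-K\le33(2V+D)/\veps$. Consequently,
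\[
8\veps N_0=160\veps\Big(P+\sum_nW_n\Big)\le0.016K+5280\,(2V+D)+0.016\sum_nW_n .
\]
Substitute these bounds into~\eqref{eq:mid}, and use $m\le N_0+N_1+K+50V$ and $\lambda/520>19000$. The idle rounds add at most $\veps m/2$ to the regret. In all, the regret of the epoch against $u$ is at most
\[
\tau\Big(B'-\frac{\veps m}2\Big)+\tau\sum_n\big(\tfrac12X_n(u)+0.016\,W_n\big).
\]
The first term is always at most $\tau B'$, and it is at most $-2\tau B'$ for a completed epoch. As $\tau$ starts at $1$ and at most doubles between epochs, these terms sum to at most $B'$.
\end{proof}

From now on, number the blocks consecutively across the epochs. Let $\cF_n$ be the history up to the last round of block $n$, without the variables $(\xi_t)_{t\in I_n}$. These variables affect neither the portfolios played in the block nor its length. Given $\cF_n$, they are therefore independent and have their original distribution, even if the market is adaptive.

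\begin{lemma}\label{lem:drift}
One has $\E[X_n(u)\mid\cF_n]\le0$. If $\tau_n=1$, then $\E[e^{X_n(u)}\mid\cF_n]=1$. If $S_n$ is accurate, then $\E[e^{W_n}\mid\cF_n]\le1$, and hence $\E[W_n\mid\cF_n]\le0$.
\end{lemma}

\begin{proof}
We condition on $\cF_n$ throughout. Given also the set $I':=\{t\in I_n:\xi_t\ne0\}$, the expectation of $\cosh Z_n$ is $\prod_{t\in I'}\cosh z_t$. For $\tau=1$ this is the second claim. In general, Jensen's inequality gives $\E\,\phi(Z_n)\le\E\sum_{t\in I'}\phi(z_t)=\frac1\tau\sum_{t\in I_n}\phi(z_t)$, which is the first.

For the last claim we may assume that the block is a noise block. Let $A:=\|Y\|^2_{\Sigma_n^-}$. By accuracy,
\[
\sigma:=\E A=\frac1\tau\sum_{t\in I_n}\|y_t\|^2_{\Sigma_n^-}\ge\frac\veps2 .
\]
As in~\eqref{eq:leverage}, $\|c_n\circ y_t\|_2^2\le1.1$ and $\|y_t\|^2_{\Sigma_n^-}\le1.1/\lambda$. Expanding the fourth moment, we get
\[
\E A^2\le\frac1\tau\sum_{t\in I_n}\|y_t\|^4_{\Sigma_n^-}+3\sigma^2\le\frac{1.1\sigma}\lambda+3\sigma^2\le3.01\sigma^2 .
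\]
By the Paley--Zygmund inequality, $\Pr(A\ge\sigma/2)\ge1/(4\cdot3.01)>0.083$. By Markov's inequality, the second acceptance test fails with probability at most $1.1/\lambda$. So the block is accepted with probability at least $0.08$, and $\E e^{W_n}\le e^{1/20}\big(1-0.08(1-e^{-1})\big)\le1$.
\end{proof}

\subsection{Proofs of Theorems~\ref{th:adaptive} and~\ref{th:oblivious}}

\begin{proof}[Proof of Theorem~\ref{th:adaptive}]
There are at most $T$ blocks. By Lemma~\ref{lem:drift}, both $\exp(\sum_nX_n(u))$ and $\exp(\sum_nW_n)$ have expectation at most $1$. By Markov's inequality and a union bound, with probability at least $1-\alpha$,
\[
\max_{u\in\cU}\sum_nX_n(u)\le\Gamma+\log(2/\alpha)\qquad\text{and}\qquad\sum_nW_n\le\log(2/\alpha).
\]
The regret bound follows from~\eqref{eq:path} and~\eqref{eq:grid}.

An epoch stores at most $M'+1$ pairs $(h_j,\,h_j^\top w_j)$. So the memory is $O(d^2+dM')$, and a round costs $O(Ld^2+dM')$. Both are $O(d^2\log(T+d))$.
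\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:oblivious}]
\step1 By~\eqref{eq:Sigma}, $\|U^\top\Sigma_n^-y\|_2=\|y\|_{\Sigma_n^-}$. Since the returns are fixed, the vectors in the definition of accuracy are determined before $\Pi$ is drawn. By Lemma~\ref{lem:JL}, the probability that some $S_n$ is inaccurate is at most $2T(d+2T)e^{-k/24}\le4(T+d)^{-6}$.

The checks~\eqref{eq:checks} ensure that Lemma~\ref{lem:stable}, \eqref{eq:small} and~\eqref{eq:feasible} hold on every run, up to a possible switch to $\ones/d$. Thus every played portfolio has entries at least $e^{-\delta T}/(2d)$, and the regret over any set of rounds is at most $(T+d)^2$. So the rounds from the first inaccurate block onwards add at most $1$ to the expected regret.

\step2 The best comparator $u\in\cU$ is not random. The parameter $\tau_n$ and the event that $S_1,\dots,S_n$ are accurate are $\cF_n$-measurable. By Lemma~\ref{lem:drift}, the sum in~\eqref{eq:path} has nonpositive expectation. Together with~\eqref{eq:grid}, this proves the regret bound.

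\step3 A round within a block costs $O(kd)$. By~\eqref{eq:small}, a closed block contains at least $\tau$ rounds, so there are $O(\log(2T))$ epochs. Each epoch has $O(M'+d)$ blocks and corrections. Forming $E_n$ row by row costs $O(kd(M'+d))$, which dominates the cost of closing a block or making a correction. The total time is therefore
\[
O\big(kdT+kd(M'+d)^2\log(2T)\big),
\]
and the memory is $O(d(k+d+M'))$. It remains to recall that $k=O(\log(T+d))$ and $M'=O(d\log(T+d))$.
\end{proof}

\appendix
\section{Auxiliary results}\label{app}

\begin{lemma}\label{lem:grid}
One has $R\le D$ on $\cU$ and $\log|\cU|\le\Gamma$. Moreover, \eqref{eq:grid} holds.
\end{lemma}

\begin{proof}
The first claim follows from $u[i]\ge1/(T+d)$. For the second,
\[
|\cU|=\binom{T+d-1}{d-1}\le\binom{T+d}d\le(1+T/d)^d(1+d/T)^T .
\]
Given $u^*\in\Delta_d$, the positive integers $\lfloor Tu^*[i]\rfloor+1$ sum to at most $T+d$. Increasing one of them if necessary and dividing by $T+d$, we obtain $u\in\cU$ with $u\ge\frac T{T+d}u^*$ entrywise. Then $\ell_t(u)\le\ell_t(u^*)+\log(1+d/T)$ for every $t$.
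\end{proof}

\begin{lemma}\label{lem:scalar}
Let $z>-1$, $Z\in\R$ and $\phi=\log\cosh$.
\begin{itemize}
\item[(i)] If $|\theta|\le1/2$, then $\log(1+z)\le(1-\theta)z+\frac45\theta^2$.
\item[(ii)] $\log(1+z)\le z-\frac12\phi(z)$.
\item[(iii)] If $|\theta|\le1$, then $\theta Z\le\phi(Z)+\theta^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply $\log x\le x-1$ to $x=(1-\theta)(1+z)$. This gives $\log(1+z)\le(1-\theta)z-\theta-\log(1-\theta)$. Moreover, $-\theta-\log(1-\theta)=\sum_{l\ge2}\theta^l/l\le4(\log2-\frac12)\theta^2\le\frac45\theta^2$.

(ii) For $z\le0$, use $\log(1+z)\le z-z^2/2$ and $\phi(z)\le z^2/2$. For $z\ge0$, compare derivatives: $z/(1+z)\ge\frac12\min\{z,1\}\ge\frac12\tanh z$.

(iii) By continuity we may assume $|\theta|<1$. With $p_\pm=(1\pm\theta)/2$, Jensen's inequality gives
\[
\phi(Z)=\log\sum_\pm p_\pm\frac{e^{\pm Z}}{1\pm\theta}\ge\theta Z-\sum_\pm p_\pm\log(1\pm\theta)\ge\theta Z-\theta^2 .\qedhere
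\]
\end{proof}

\begin{lemma}[Achlioptas~\cite{ach}]\label{lem:JL}
Let $\Pi$ have $k$ rows and independent uniform entries $\pm k^{-1/2}$. For any fixed vector $x$ and any $\eta\in(0,1)$,
\[
\Pr\Big(\big|\|\Pi x\|_2^2-\|x\|_2^2\big|>\eta\|x\|_2^2\Big)\le2\exp\Big(-\frac k2\Big(\frac{\eta^2}2-\frac{\eta^3}3\Big)\Big).
\]
For $\eta=1/2$ the right-hand side equals $2e^{-k/24}$.
\end{lemma}

\end{document}
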